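# A Fixed-$T$ Consistent and Large-$T$ Efficient Estimator for Dynamic Logit Panel Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dynamic logit models with fixed effects are estimated in two ways. Moment methods remove the fixed effects exactly, but they draw on exponentially many moment conditions, and their efficiency in long panels has been unknown. Bias-corrected likelihood methods are efficient, but they need the number of periods $T$ to grow like a power of the number of units $N$. We show that exactness and efficiency are compatible. The results cover binary and ordered logit models with any number of lags, and multinomial logit models with one lag. We construct a moment function that has mean exactly zero and lies within $O(1)$, in mean square, of the efficient parametric score. The bound is uniform over $T$, fixed effects, initial conditions and bounded covariate paths, and the function takes $O(T\log T)$ operations to compute. It follows that the semiparametric information is within a constant of the parametric information, and this order is sharp. The resulting estimator is $\sqrt{NT}$-consistent and asymptotically normal without bias whenever $N\to\infty$ and $T$ exceeds a constant. It is efficient if $T\to\infty$, however slowly.

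## 1. Introduction

Discrete outcomes such as employment, brand choice and self-reported health are persistent. The persistence may come from an effect of past outcomes on current ones, or from permanent differences between units (Heckman, 1981). Dynamic logit models with fixed effects separate the two without restricting how the unit effects relate to covariates or initial conditions. Their main difficulty is the incidental parameter problem of Neyman and Scott (1948).

One response is to eliminate the fixed effects exactly. Conditional likelihood does so in static models and in dynamic models without covariates (Chamberlain, 1980, 1985). With continuous covariates and dynamics, it requires matching and converges slowly (Honoré and Kyriazidou, 2000). Kitazawa (2022) and Honoré and Weidner (2025) found moment conditions that need no matching, the latter by functional differencing (Bonhomme, 2012). Extensions to general lags and to ordered and multinomial outcomes are due to Dano (2023), Honoré, Muris and Weidner (2025), and Dano, Honoré and Weidner (2026). These conditions are numerous. The binary model with one lag has $2^T-2T$ of them for each covariate path (Kruiniger, 2020; Dobronyi, Gu and Kim, 2021).

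The other response is to correct the bias of maximum likelihood (Carro, 2007; Hahn and Kuersteiner, 2011; Dhaene and Jochmans, 2015). Higher-order versions are studied by Dhaene and Weidner (2023) and Bonhomme, Jochmans and Weidner (2024). A correction that leaves a bias of order $T^{-k}$ gives centered inference only if $N/T^{2k-1}\to0$, and it is inconsistent for fixed $T$.

In the static binary model, conditional likelihood removes the need to choose, because it is both exact and efficient (Hahn, 1997). Much less is known about efficiency in dynamic models. Gu, Hahn and Kim (2023) treat $T=3$ without covariates. Dano (2023) raises the question with covariates and answers it for $T=3$. For general $T$, the best exact moment function is a projection of the score (Bonhomme, 2012; Bonhomme, Jochmans and Weidner, 2026), taken in a space of exponential dimension. To our knowledge, it has remained open how much information survives this projection, and whether a tractable estimator can recover it.

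We answer both questions with an instrumental variable construction. After a change of variable, the models have residuals that are linear in the fixed effect. We multiply these residuals by instruments built from the past, which stay close to the optimal instruments. We steer them, period by period, so that the accumulated sum ends up almost free of the fixed effect. The little dependence that remains is removed exactly, using later outcomes.

Several ingredients come from earlier work.

- Pairing past instruments with a transformation based on later outcomes is the principle of forward orthogonal deviations (Arellano and Bover, 1995).
- The statistics $Z$ and $\varphi_j$ in Section 2.2 are transition functions of Kitazawa (2022) and Dano (2023).
- Sequentially chosen weights that enforce a balance condition appear in Deshpande et al. (2018), for adaptive linear regression.
- We also use the martingale decomposition of Gordin (1969), a geometric series familiar from unbiased estimation of reciprocals (Booth, 2007), and the second-order scores of Waterman and Lindsay (1996).

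The paper has three main results. First, we construct an exact moment function whose mean squared distance from the efficient parametric score is bounded. Second, we deduce that eliminating the fixed effects costs a bounded amount of information per unit, out of a total of order $T$. We also show that this cost need not vanish. Third, we obtain one estimator that is consistent for every fixed $T$ above a constant, with relative efficiency $1-O(1/T)$ and no condition linking $N$ and $T$. The results need neither stationarity nor a bound on the fixed effects. They also apply to the static ordered logit model, where existing fixed-$T$ estimators combine binary conditional likelihoods (Baetschmann, Staub and Winkelmann, 2015; Muris, 2017).

**Notation.** We write $|\cdot|$ for the Euclidean or Frobenius norm, $\mathbf 1$ for a vector of ones, $\mathrm I$ for an identity matrix, and $\preceq$ for the positive semidefinite order. The logistic distribution function is $\Lambda$. Positive constants $c,C$ may change between lines and depend only on the quantities in Assumption 3.1. The relation $x\lesssim y$ means $x\le Cy$.

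**Outline.** Section 2 describes the models and the estimator, Section 3 states the results, and Section 4 concludes. The proofs are in the appendix.

## 2. Models and Estimator

### 2.1 Ordered and Multinomial Models

For units $i=1,\dots,N$ we observe outcomes $Y_{it}\in\{0,\dots,J\}$ in periods $t=1,\dots,T$, with $T\ge2$. We also observe $p\ge1$ initial outcomes and a path of strictly exogenous covariates. Except in Section 3.2, we condition on these and on the fixed effect $\alpha_i$. We drop $i$ when only one unit is involved.

Let $L_t=(Y_{t-1},\dots,Y_{t-p})$ be the state, and let $\mathcal F_t$ be generated by $Y_1,\dots,Y_t$. The regressors $X_{tj}=X_{tj}(L_t)\in\mathbb R^d$ are known functions of the state. They may depend on $i$, $t$ and the covariate path in any way. The parameter of interest is $\theta\in\Theta\subset\mathbb R^d$.

The **ordered model** has a fixed effect of dimension $q=1$:
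$$
P(Y_t\ge j\mid\mathcal F_{t-1})=\Lambda(X_{tj}^\top\theta+\alpha),\qquad j=1,\dots,J. \tag{O}
$$
The thresholds are part of $\theta$. The usual binary model is the case $J=1$ with $X_{t1}=(Y_{t-1},x_t^\top)^\top$.

The **multinomial model** has $p=1$ and a fixed effect of dimension $q=J$. With $X_{t0}=0$ and $\alpha_0=0$,
$$
P(Y_t=j\mid\mathcal F_{t-1})=\frac{\exp(X_{tj}^\top\theta+\alpha_j)}{\sum_{k=0}^J\exp(X_{tk}^\top\theta+\alpha_k)},\qquad j=0,\dots,J. \tag{M}
$$

Let $s_t^\theta$ and $s_t^\alpha$ be the gradients of the period-$t$ log-likelihood in $\theta$ and $\alpha$. The efficient parametric score $S^*$ and its variance $\mathcal I$ are defined by
$$
b=\Big(\sum_tE\,s^\theta_ts_t^{\alpha\top}\Big)\Big(\sum_tE\,s^\alpha_ts_t^{\alpha\top}\Big)^{-1},\qquad s_t=s_t^\theta-b\,s_t^\alpha,\qquad S^*=\sum_{t=1}^Ts_t,\qquad \mathcal I=E\,S^*S^{*\top}.
$$
The matrix $(\sum_i\mathcal I_i)^{-1}$ is the Cramér–Rao bound for $\theta$ when $\alpha_1,\dots,\alpha_N$ are parameters. The score $S^*$ is infeasible because it depends on $\alpha$.

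### 2.2 Residuals and Anchors

We replace $\alpha$ by the vector $z$ with coordinates $z_j=e^{\alpha_j}/(1+\sum_{k=1}^qe^{\alpha_k})$. It lies in the interior of the compact simplex
$$
\mathcal Z=\Big\{\zeta\in\mathbb R^q:\ \zeta_j\ge0,\ \ \zeta_0:=1-\sum_{j=1}^q\zeta_j\ge0\Big\}.
$$
Write $\bar\zeta=(\zeta_0,\dots,\zeta_q)^\top$. Both models extend continuously to $\mathcal Z$, and $E_\zeta$ denotes expectation at $(\theta,\zeta)$. Expectations given $L_t$ are computed from the transition probabilities, so they are defined at every state.

**Residuals.** Put $r_{tj}=\exp(X_{tj}^\top\theta)$ and $B_{tj}=1\{Y_t\ge j\}$. Define $R_t(\zeta)\in\mathbb R^J$ by
$$
\text{(O):}\ \ R_{tj}(\zeta)=r_{tj}^{-B_{tj}}(B_{tj}-\zeta),\qquad\quad
\text{(M):}\ \ R_{tj}(\zeta)=r_{tY_t}^{-1}\big(1\{Y_t=j\}-\zeta_j\big).
$$
Each weight cancels the index in the numerator of the choice probability. Hence
$$
E_\zeta[R_t(\zeta)\mid L_t]=0\qquad\text{for all }\zeta\in\mathcal Z. \tag{1}
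$$
The residual is affine in $\zeta$, and we set $D_t=-\partial R_t/\partial\zeta^\top$. Let $e_t(\zeta)$ denote its first $q$ coordinates. Then $\partial e_t/\partial\zeta^\top=-w_t\mathrm I$, where $w_t=r_{t1}^{-B_{t1}}$ in (O) and $w_t=r_{tY_t}^{-1}$ in (M).

The residuals span all functions with conditional mean zero. If $E_\zeta[f(Y_t)\mid L_t]=0$, then $f(Y_t)=h^\top R_t(\zeta)$ for every value of $Y_t$, where
$$
\text{(O):}\ \ h_j=\frac{r_{tj}\{f(j)-f(j-1)\}}{1-\zeta+\zeta r_{tj}},\qquad\quad
\text{(M):}\ \ h_j=r_{tj}f(j)-f(0). \tag{2}
$$
For (O), expand $f$ in the indicators $B_{tj}$ and subtract conditional means. For (M), substitute $h$ and use $\sum_{j=0}^J\zeta_jr_{tj}f(j)=0$.

**Anchors.** An anchor is a statistic $A_v\in\mathbb R^{q+1}$, computed from a fixed number $\nu$ of periods after period $v$, such that
$$
E_z[A_v\mid\mathcal F_v]=a_v\,\bar z,\qquad a_v=a_v(\theta,z)\ge c\ \text{ nonrandom}. \tag{3}
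$$

In (O), take $\nu=p+1$ and $\rho=\exp\{X_{v+\nu,1}(0,\dots,0)^\top\theta\}$. Set
$$
Z=\sum_{t=v+1}^{v+\nu}B_{t1}\prod_{s=v+1}^{t-1}(1-B_{s1})(1-r_{s1}/\rho),\qquad A_v=(1-Z,\ Z/\rho)^\top .
$$

In (M), take $\nu=2(J+1)$. For $j=0,\dots,J$, with $t=v+2j+1$, set
$$
\Gamma_{jk}=\exp\{X_{t+1,k}(j)^\top\theta\},\qquad
\varphi_j=\frac{1\{Y_t=j\}\,r_{t,Y_{t+1}}}{r_{tj}\,\Gamma_{j,Y_{t+1}}},\qquad
A_v=\operatorname{adj}\{\mathrm I-\operatorname{diag}(\varphi)\Gamma\}\,\mathbf 1,
$$
where $\operatorname{adj}$ is the adjugate. Lemma A.3 verifies (3) in both cases.

Two consecutive anchors let us evaluate a quadratic at the unknown $z$. A polynomial $M$ of degree at most two equals $\bar\zeta^\top[M]\bar\zeta$ for a unique symmetric matrix $[M]$. Define
$$M\langle v\rangle=A_v^\top[M]A_{v+\nu},$$
which is linear in $M$. If the coefficients of $M$ are $\mathcal F_v$-measurable, then (3) gives
$$
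E_z[M\langle v\rangle\mid\mathcal F_v]=a_va_{v+\nu}\,M(z). \tag{4}
$$
We write $1\langle v\rangle$ when $M$ is the constant one.

### 2.3 The Steered Score Estimator

The construction is applied to each coordinate of the score separately. We therefore treat $s_t$ as a scalar, and write $s_t(\zeta)=h_t(\zeta)^\top R_t(\zeta)$ using (2).

For $u\in\mathcal Z$, the gradient of $\zeta\mapsto h_t(u)^\top R_t(\zeta)$ is $G_t(u)=-D_t^\top h_t(u)$. Define the forecast of the remaining gradients, and its innovation, by
$$
F_t(u)=E_u\Big[\sum_{s=t}^TG_s(u)\,\Big|\,L_t\Big],\qquad \xi_t(u)=G_t(u)+F_{t+1}(u)-F_t(u), \tag{5}
$$
with $F_{T+1}=0$. Since $E_u[\xi_t(u)\mid L_t]=0$, formula (2) gives a $q\times J$ matrix $K_t(u)$, a function of $L_t$, with
$$\xi_t(u)=K_t(u)R_t(u).$$
Put $\tilde G_t(u)=K_t(u)D_t+D_t^\top K_t(u)^\top$, and define $\tilde F_t$ and $\tilde\xi_t$ from $\tilde G_t$ as in (5).

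The tuning constants depend only on the bounds in Assumption 3.1 below. Let $\bar w$ bound all $r_{tj}$ and $1/r_{tj}$. Let $c_1$ and $C_1$ be positive constants with $a_va_{v+\nu}\ge c_1$ and $|1\langle v\rangle|\le C_1$. Set
$$
\kappa=4\bar w,\qquad m_t=T+1-t+4\bar w^2,\qquad \varepsilon=c_1/C_1^2,\qquad n=\lfloor T/2\rfloor .
$$

**Definition 2.1 (Steered Score).** Fix $\theta$, put $M_0=0$, and write $\Delta M_t=M_t-M_{t-1}$. The steered score $S(\theta)$ is obtained in three steps.

1. Let $\tilde z_1=0$. For $t\ge2$, let $\tilde z_t$ solve $\sum_{s<2^{\lfloor\log_2t\rfloor}}e_s(\zeta)=0$. It is a weighted average of vertices of $\mathcal Z$. For $t\le n$, set
$$
\Delta M_t(\zeta)=\hat h_t(\zeta)^\top R_t(\zeta),\qquad \hat h_t(\zeta)=h_t(\tilde z_t)+\partial_\zeta h_t(\tilde z_t)(\zeta-\tilde z_t).
$$

2. Let $u=\tilde z_{n+1}$. For $t\ge n$, forecast the final gradient and Hessian in $\zeta$ by
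$$
Q_t=\nabla M_t(u)+F_{t+1}(u),\qquad \tilde Q_t=\nabla^2M_t+\tilde F_{t+1}(u).
$$
For $n<t\le T$, set
$$
\Delta M_t(\zeta)=\{h_t(u)-K_t(u)^\top(\zeta-u)\}^\top R_t(\zeta)+\frac{\kappa}{m_t}\Big\{Q_{t-1}+\tfrac12\tilde Q_{t-1}(\zeta-u)\Big\}^\top e_t(\zeta). \tag{6}
$$

3. Let $\bar l=\lfloor T/(2\nu)\rfloor$, $v_l=T-2\nu l$ and $\chi_l=1-\varepsilon\,1\langle v_l\rangle$. Set
$$
S(\theta)=\varepsilon\sum_{l=1}^{\bar l}M_{v_l}\langle v_l\rangle\,\chi_1\cdots\chi_{l-1}. \tag{7}
$$

Each $M_t$ is a polynomial of degree at most two. The statistic $S(\theta)$ depends only on $\theta$ and the data.

**Definition 2.2 (Estimator).** Let $\check\theta$ maximize the profile likelihood over $\Theta$, with the fixed effects concentrated out. The estimator $\hat\theta$ is the root of $\Psi(\theta)=N^{-1}\sum_iS_i(\theta)$ in $\Theta$ closest to $\check\theta$, and equals $\check\theta$ if there is no root. The variance estimator is
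$$
\hat V=\hat{\mathcal G}^{-1}\hat\Omega\,\hat{\mathcal G}^{-\top},\qquad \hat{\mathcal G}=-\partial_\theta\Psi(\hat\theta),\qquad \hat\Omega=N^{-1}\sum_iS_i(\hat\theta)S_i(\hat\theta)^\top .
$$

**Remark 2.1 (Role of the Three Steps).** Step 1 follows the optimal instruments with a second-order error. In step 2, the term with $K_t$ cancels the innovations in the forecast gradient. The term with $\kappa/m_t$ spreads any remaining imbalance over the periods that are left. As a result, $M_T(\zeta)$ varies by only $O(1)$ over $\mathcal Z$, for every outcome path. Even a very noisy substitute for $z$ therefore does little harm in step 3. The weights in (7) decay geometrically from the end of the panel and sum to almost one, which neutralizes the unknown factors $a_v$.

**Remark 2.2 (Computation).** The sequence $\tilde z_t$ takes $O(\log T)$ values. At each value, $b$, its derivative and the forecasts follow from forward and backward passes over a fixed number of states. One evaluation of $S_i(\theta)$ thus takes $O(T\log T)$ operations.

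## 3. Main Theorems

The following condition is maintained throughout.

**Assumption 3.1 (Design).** The integers $J,p,d$ are fixed, and $\Theta$ is compact and convex with nonempty interior. There is a constant $\bar c$ such that $|X_{tj}|\le\bar c$ for all units, periods and states. In (O), also $(X_{tj}-X_{t,j+1})^\top\theta\ge1/\bar c$ for $1\le j<J$ and $\theta\in\Theta$.

The last requirement keeps the thresholds apart and is vacuous in the binary model. We denote the true parameter by $\theta^0$.

### 3.1 Exactness and Approximation of the Efficient Score

**Theorem 3.1 (Properties of the Steered Score).** There are constants $C,\varrho_0>0$ such that the following hold in models (O) and (M). They hold for every $T$, $\theta^0\in\Theta$, $\alpha\in\mathbb R^q$, initial state and covariate path.

(i) $E\,S(\theta^0)=0$.

(ii) $E|S(\theta^0)-S^*|^2\le C$.

(iii) $E\|S\|^2\le CT^2$. Here $\|S\|$ is the supremum of the norms of $S$ and its first two derivatives over $\{\theta\in\Theta:|\theta-\theta^0|\le\varrho_0\}$.

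### 3.2 The Semiparametric Information Bound

In this subsection, the covariates, the initial state and $\alpha$ are drawn from an unknown and unrestricted joint distribution. Let $\mathcal I_{\rm sp}$ be the semiparametric information for $\theta$ from one unit. It is the variance of the observed-data score after projecting out the scores for that distribution.

**Theorem 3.2 (Cost of Eliminating the Fixed Effects).** Suppose that the support of $\alpha$, given the covariates and the initial state, almost surely has nonempty interior.

(i) For every $T$,
$$E\mathcal I-C\,\mathrm I\ \preceq\ \mathcal I_{\rm sp}\ \preceq\ E\mathcal I .$$

(ii) In the binary model with $X_{t1}=Y_{t-1}$ and $\theta^0=0$,
$$E\mathcal I-\mathcal I_{\rm sp}\ \ge\ 2(1-1/T)\,E[z^2(1-z)^2].$$

Thus the constant in part (i) cannot be replaced by a sequence tending to zero.

### 3.3 Inference Theory

We return to nonrandom designs and fixed effects. These, as well as $T$ and $\theta^0$, may change with $N$.

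**Assumption 3.2 (Sampling and Nonsingularity).** The units are independent, and $\theta^0$ is at distance at least $1/\bar c$ from the boundary of $\Theta$. For a constant $\lambda>0$, the matrix $\bar{\mathcal I}=N^{-1}\sum_i\mathcal I_i$ satisfies $\bar{\mathcal I}\succeq\lambda T\,\mathrm I$.

**Example 3.1 (Binary Model with One Lag).** Let $X_{t1}=(Y_{t-1},x_t^\top)^\top$. A unit with $|\alpha_i|\le\bar c$ has choice probabilities bounded away from zero. For $\delta=(\delta_1,\delta_2^\top)^\top$, this gives
$$
\delta^\top\mathcal I_i\delta\ \gtrsim\ \min_{g}\sum_tE(\delta_1Y_{t-1}+\delta_2^\top x_t-g)^2\ \gtrsim\ T\delta_1^2+\sum_t\{\delta_2^\top(x_t-\bar x)\}^2,
$$
where $\bar x$ is the time average. So the information condition holds if such units make up a fixed fraction of the sample and their pooled within-unit covariance matrix of $x_t$ is uniformly nonsingular. The other fixed effects are arbitrary.

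**Theorem 3.3 (Asymptotic Normality and Efficiency).** Under Assumptions 3.1 and 3.2 there is a $T_0$, depending only on the quantities in those assumptions, with the following property. Along any sequence with $N\to\infty$ and $T\ge T_0$,
$$
\sqrt N\,V^{-1/2}(\hat\theta-\theta^0)\ \to_d\ \mathrm N(0,\mathrm I),\qquad T(\hat V-V)\to_P0,
$$
for nonrandom matrices $V$ that satisfy
$$
\Big(1-\frac{C}{\lambda T}\Big)\bar{\mathcal I}\ \preceq\ V^{-1}\ \preceq\ \bar{\mathcal I}.
$$
In particular, if $T\to\infty$ at any rate, then $(\sum_i\mathcal I_i)^{1/2}(\hat\theta-\theta^0)\to_d\mathrm N(0,\mathrm I)$.

**Remark 3.1 (The Condition on $T$).** The same estimator and standard errors apply whether $T$ is fixed, grows slowly, or exceeds $N$. The threshold $T_0$ plays no part in removing bias, since Theorem 3.1(i) holds for all $T$. It ensures that the Jacobian is nonsingular and that $\check\theta$ selects the right root.

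## 4. Concluding Remarks

In dynamic logit panels, exact elimination of the fixed effects costs the information in a bounded number of periods. A single estimating equation, computable in nearly linear time, recovers all but a bounded amount of the information in the exponentially many moment conditions.

The results have limits. We have not optimized $C$, $T_0$ or the tuning constants, and we have not studied finite-sample performance. The dimension of $\theta$ is fixed, which excludes a full set of time dummies when $T$ grows. The multinomial model has one lag. That restriction enters only through the anchors, so the theorems would extend to more lags given smooth statistics satisfying (3).

# Appendix A. Technical Proofs

## A.1 Auxiliary Lemmas

Call a family of functions of $(\theta,\zeta)\in\Theta\times\mathcal Z$ *smooth* if its derivatives of each order, including order zero, are bounded uniformly over $t$, $T$, designs and outcome values.

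In (O), write $\Lambda_{tj}=\zeta r_{tj}/(1-\zeta+\zeta r_{tj})$, with $\Lambda_{t0}=1$ and $\Lambda_{t,J+1}=0$. Put $\dot\Lambda_{tj}=\Lambda_{tj}(1-\Lambda_{tj})$. For $0<j<J$,
$$
P_\zeta(Y_t=j\mid L_t)=\Lambda_{tj}(1-\Lambda_{t,j+1})(1-r_{t,j+1}/r_{tj}). \tag{A.1}
$$
In both models, therefore,
$$
P_\zeta(Y_t=j\mid L_t)=\omega_j(\zeta)\,\psi_{tj},\qquad \psi_{tj}\ge c\ \text{ smooth}. \tag{A.2}
$$
In (M), $\omega_j=\zeta_j$. In (O), $\omega_0=1-\zeta$, $\omega_J=\zeta$, and $\omega_j=\zeta(1-\zeta)$ otherwise. In each case $\sum_j\omega_j\ge1$.

**Lemma A.1 (Forgetting the State).** Let $g_s$ be a function of $(L_s,Y_s)$, and put $g_{ts}(\sigma)=E_\zeta[g_s\mid L_t=\sigma]$ for $t\le s$.

(a) For a constant $\tau<1$, $|g_{ts}(\sigma)-g_{ts}(\sigma')|\lesssim\tau^{s-t}\max|g_s|$.

(b) If $g_s$ is smooth, then so are $g_{ts}(\sigma)$ and $\sum_{s=t}^T\{g_{ts}(\sigma)-g_{ts}(\sigma')\}$.

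*Proof.* Let $P_t$ be the transition matrix from $L_t$ to $L_{t+1}$, so that $g_{ts}=P_t\cdots P_{s-1}g_{ss}$. By (A.2), all rows of a product of $p$ consecutive matrices dominate a common measure of mass at least $c^p$. Such a product contracts the oscillation of a vector by the factor $1-c^p$. This proves (a).

A derivative of order $k$ of $g_{ts}$ is a sum of at most $(s-t+1)^k$ products, each with at most $k$ differentiated factors. A differentiated $P_v$ annihilates constants, so it maps a vector of oscillation $x$ to one of norm $O(x)$. Applying (a) to the undifferentiated stretches shows that each product has oscillation $O(\tau^{s-t})$. Summing over products and over $s$ proves the second claim in (b).

If the leftmost differentiated matrix is $P_v$, the same argument bounds the norm of the product by $O(\tau^{s-v})$. There are at most $(s-v+1)^k$ such products, so these bounds are summable over $v$. The product with no differentiated matrix is bounded. This proves the first claim. ∎

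**Lemma A.2 (Smoothness and Orthogonality).** The functions $b$, $s_t$, $h_t$, $G_t$, $\xi_t$, $K_t$, $\tilde G_t$, $\tilde\xi_t$, $F_t/m_t$ and $\tilde F_t/m_t$ extend to smooth functions on $\Theta\times\mathcal Z$. Moreover, $F_1(z)=0$.

*Proof.* The scores $s^\theta_t$ and $s^\alpha_t$ are smooth. This is immediate in (M) and follows from (A.1) in (O). We next treat $b$.

In (O), $s_t^\alpha=1-\Lambda_{t,Y_t}-\Lambda_{t,Y_t+1}$. The information equality gives
$$
b=\frac{\sum_tE_\zeta[\dot\Lambda_{t,Y_t}X_{t,Y_t}+\dot\Lambda_{t,Y_t+1}X_{t,Y_t+1}]}{\sum_tE_\zeta[\dot\Lambda_{t,Y_t}+\dot\Lambda_{t,Y_t+1}]},
$$
where terms with index $0$ or $J+1$ vanish. For $1\le j\le J$, $\dot\Lambda_{tj}$ is $\zeta(1-\zeta)$ times a smooth function bounded away from zero. Divide the numerator and denominator by $T\zeta(1-\zeta)$. Both are then smooth by Lemma A.1, and the denominator is at least $c$.

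In (M), let $b_1,\dots,b_J$ be the columns of $b$, and put $b_0=0$. Write $\pi_{tj}=\zeta_j\psi_{tj}$ for the choice probabilities. On $\{Y_t=j\}$,
$$s_t=\sum_k\pi_{tk}\{X_{tj}-X_{tk}-(b_j-b_k)\}.$$
The normal equations for $b$ are $\sum_tE_\zeta[s_t1\{Y_t=j\}]=0$ for $j=0,\dots,J$. After division by $T\zeta_j$, they read
$$
\sum_k\zeta_kc_{jk}(b_j-b_k)=\sum_k\zeta_kx_{jk},
$$
where
$$
c_{jk}=\frac1T\sum_tE_\zeta[\psi_{tj}\psi_{tk}],\qquad x_{jk}=\frac1T\sum_tE_\zeta[\psi_{tj}\psi_{tk}(X_{tj}-X_{tk})].
$$
These coefficients are smooth, and $c_{jk}\ge c_0$ for a constant $c_0>0$.

Only differences of the $b_j$ enter. We may therefore normalize by $\sum_k\zeta_kb_k=0$ instead of $b_0=0$, and add $c_0\sum_k\zeta_kb_k$ to each left side. The resulting matrix has nonpositive off-diagonal entries and row sums $c_0$, throughout $\mathcal Z$. Its inverse has maximum-row-sum norm at most $1/c_0$, so the solution is smooth.

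Hence $s_t$, $h_t$ and $G_t$ are smooth, and so is $F_t/m_t$ by Lemma A.1. The innovation $\xi_t$ is $G_t+F_{t+1}$ minus its mean given $L_t$. It is unchanged if we subtract from $F_{t+1}$ its value at a fixed state. It is therefore smooth by the second claim of Lemma A.1(b). Formula (2) then covers $K_t$ and $\tilde G_t$, and the same reasoning covers $\tilde F_t/m_t$ and $\tilde\xi_t$.

Finally, differentiating (1) at $\zeta=z$ gives
$$E[D_t\mid L_t]=E[R_t(z)s_t^{\alpha\top}\mid L_t]\,\partial\alpha/\partial z^\top.$$
Thus $F_1(z)^\top=-\sum_tE[s_ts_t^{\alpha\top}]\,\partial\alpha/\partial z^\top$, which is zero by the definition of $b$. ∎

**Lemma A.3 (Anchors).** The statistics $A_v$ are smooth and satisfy (3).

*Proof.* Smoothness is clear from the formulas.

In (O), put $z'=\rho z/(1-z+\rho z)$ and $r_t'=r_{t1}/\rho$. Then $P(B_{t1}=1\mid\mathcal F_{t-1})=z'r_t'/(1-z'+z'r_t')$. Define
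$$Z_{v+\nu}=B_{v+\nu,1},\qquad Z_t=B_{t1}+(1-B_{t1})(1-r_t')Z_{t+1},$$
so that $Z=Z_{v+1}$. We claim that $E[Z_t\mid\mathcal F_{t-1}]=z'$ on the event $\{Y_{v+1}=\dots=Y_{t-1}=0\}$.

For $t=v+\nu$, the state is zero on this event, so $r_t'=1$ and the claim holds. Backward induction then gives
$$
E[Z_t\mid\mathcal F_{t-1}]=\frac{z'r_t'+(1-z')(1-r_t')z'}{1-z'+z'r_t'}=z'.
$$
Taking $t=v+1$ yields (3) with $a_v=1/(1-z+\rho z)$.

In (M), with $t=v+2j+1$,
$$
E[\varphi_j\mid\mathcal F_{t-1}]=\frac{z_j}{\sum_kz_kr_{tk}}\sum_k\frac{z_k\Gamma_{jk}}{(\Gamma\bar z)_j}\frac{r_{tk}}{\Gamma_{jk}}=\frac{z_j}{(\Gamma\bar z)_j},
$$
which is nonrandom. The entries of $A_v$ have degree at most one in each $\varphi_j$, and the $\varphi_j$ use successive pairs of periods. By iterated expectations, $E[A_v\mid\mathcal F_v]$ is obtained by replacing each $\varphi_j$ by its mean. This gives
$$
E[A_v\mid\mathcal F_v]=\operatorname{diag}(\bar z)\operatorname{adj}(\mathrm I-\mathsf P)\operatorname{diag}(\bar z)^{-1}\mathbf 1,\qquad \mathsf P_{jk}=\frac{\Gamma_{jk}z_k}{(\Gamma\bar z)_j}.
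$$

The matrix $\mathsf P$ is stochastic, with $\mathsf P_{jk}\ge cz_k$. Its eigenvalue one is therefore simple, and the other eigenvalues $\lambda_1,\dots,\lambda_J$ have modulus at most $1-c$. Let $\pi$ be its stationary distribution. Letting $x\uparrow1$ in $\det(\mathrm I-x\mathsf P)(\mathrm I-x\mathsf P)^{-1}$ gives
$$\operatorname{adj}(\mathrm I-\mathsf P)=\prod_{k=1}^J(1-\lambda_k)\,\mathbf 1\pi^\top.$$
Hence (3) holds with $a_v=\prod_k(1-\lambda_k)\sum_j\pi_j/z_j\ge c^J$. ∎

**Lemma A.4 (Steering).** Let $\gamma_t=\kappa w_t$, so that $4\le\gamma_t\le4\bar w^2\le m_t$. Suppose that adapted vectors or matrices satisfy
$$
U_t=(1-\gamma_t/m_t)U_{t-1}+\eta_t+\beta_t,\qquad n<t\le T.
$$

(a) If $E[\eta_t\mid\mathcal F_{t-1}]=0$, then for $k\in\{1,2\}$,
$$
\sum_{t>n}\frac{E|U_{t-1}|^2}{m_t^{k+1}}\ \lesssim\ \frac{E|U_n|^2}{T^k}+\sum_{t>n}\Big(\frac{E|\eta_t|^2}{m_t^k}+\frac{E|\beta_t|^2}{m_t^{k-1}}\Big).
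$$

(b) If $U_n/T$ and $\eta_t+\beta_t$ are smooth, then so is $U_t/m_{t+1}$.

*Proof.* (a) Expand $|U_t|^2$ and use $(1-\gamma_t/m_t)^2\le1-4/m_t$. The inner product of $U_{t-1}$ and $\eta_t$ has mean zero. The other cross terms involving $U_{t-1}$ are at most
$$
2|U_{t-1}|\big(C|\eta_t|/m_t+|\beta_t|\big)\le |U_{t-1}|^2/m_t+C|\eta_t|^2+Cm_t|\beta_t|^2 .
$$
With $\mu_t=E|U_t|^2$, we obtain
$$\mu_t\le(1-3/m_t)\mu_{t-1}+C\big(E|\eta_t|^2+m_tE|\beta_t|^2\big).$$
Since $m_{t+1}=m_t-1\ge m_t/2$ and $1-3/m_t\le(1-1/m_t)^{k+1}$,
$$
\frac{\mu_t}{m_{t+1}^k}\le\frac{\mu_{t-1}}{m_t^k}-\frac{\mu_{t-1}}{m_t^{k+1}}+C\Big(\frac{E|\eta_t|^2}{m_t^k}+\frac{E|\beta_t|^2}{m_t^{k-1}}\Big).
$$
Sum over $t$ and use $m_{n+1}\ge T/2$.

(b) If $|U_{t-1}|\le C'm_t$, then $|U_t|\le C'(m_t-4)+C\le C'm_{t+1}$, provided $C'\ge C/3$. This bounds $U_t/m_{t+1}$ by induction on $t$. Each derivative of $U_t$ obeys the same recursion. Its forcing term consists of derivatives of $\eta_t+\beta_t$, and derivatives of $\gamma_t$ times lower derivatives of $U_{t-1}/m_t$. Induction on the order completes the proof. ∎

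**Lemma A.5 (Preliminary Estimator).** Under Assumption 3.2, for every $\varrho>0$ there is a $T_1$ such that $P(|\check\theta-\theta^0|\ge\varrho)\to0$ whenever $N\to\infty$ and $T\ge T_1$.

*Proof.* Let $\ell_i(\theta,\alpha)$ be the log-likelihood of unit $i$, and put $\ell_i(\theta)=\sup_\alpha\ell_i(\theta,\alpha)$. Write $\delta=\theta-\theta^0$.

*Step 1.* We show that for every $\alpha$,
$$
E\ell_i(\theta^0,\alpha_i)-E\ell_i(\theta,\alpha)\ \gtrsim\ \delta^\top\mathcal I_i\delta. \tag{A.3}
$$
The left side is $\sum_tE\,\mathrm{KL}_t$, where $\mathrm{KL}_t$ is the Kullback–Leibler divergence between the two laws of $Y_t$ given $L_t$.

Consider (M). Put $g=\alpha-\alpha_i$ and $x_j=X_{tj}^\top\delta+g_j$. Let $\pi_j$ be the true choice probabilities, and let $x_*=\log\sum_j\pi_je^{x_j}$. Since $e^x-1-x\ge\min(x^2,1)/3$,
$$
\mathrm{KL}_t=\sum_j\pi_j\{e^{x_j-x_*}-1-(x_j-x_*)\}\ \gtrsim\ \sum_j\pi_j\min\{(x_j-x_*)^2,1\}.
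$$
Let $k$ index the largest coordinate of $\bar z$. Then $\pi_k\ge c$, so the same lower bound holds with $x_k$ in place of $x_*$.

Let $C_2$ bound $|X_{tj}^\top\delta|$, and let $\bar g_j$ be $g_j-g_k$ truncated at $\pm(2C_2+1)$. Put $\bar x_j=X_{tj}^\top\delta+\bar g_j$. The difference $\bar x_j-\bar x_k$ is bounded, and it equals $x_j-x_k$ unless $|x_j-x_k|\ge1$. Hence $\mathrm{KL}_t\gtrsim\operatorname{Var}_\pi(\bar x)$. Equivalently,
$$
\mathrm{KL}_t\ \gtrsim\ E[(\delta^\top s^\theta_t+\tilde g^\top s^\alpha_t)^2\mid L_t], \tag{A.4}
$$
where $\tilde g_j=\bar g_j-\bar g_0$ depends on neither $t$ nor the state.

In (O), apply this argument to each binary variable $B_{tj}$, whose divergence is at most $\mathrm{KL}_t$. With $\tilde g$ the truncation of $\alpha-\alpha_i$ and $\bar x_j=X_{tj}^\top\delta+\tilde g$, we get $\mathrm{KL}_t\gtrsim\sum_j\dot\Lambda_{tj}\bar x_j^2$. The right side of (A.4) equals
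$$\sum_{j=0}^J\frac{(\dot\Lambda_{tj}\bar x_j-\dot\Lambda_{t,j+1}\bar x_{j+1})^2}{P(Y_t=j\mid L_t)}.$$
Every denominator is at least $cz(1-z)$, while $\dot\Lambda_{tj}\lesssim z(1-z)$. So (A.4) holds here too. Summing (A.4) over $t$ and minimizing over $\tilde g$ gives (A.3).

*Step 2.* Fix $\epsilon\in(0,1/2)$. Choose a finite grid in the interior of $\mathcal Z$ such that each $\zeta$ has a grid point $\zeta'$ with $\bar\zeta'\ge(1-\epsilon)\bar\zeta$ coordinatewise. Then $|\zeta'-\zeta|\le2\epsilon$. By (A.2), restricting the supremum in $\ell_i(\theta)$ to the grid lowers it by at most $C\epsilon T$.

At each grid point, the log-likelihood has variance at most $C_\epsilon T$, by Lemma A.1(a). Using (A.3) and $\ell_i(\theta^0)\ge\ell_i(\theta^0,\alpha_i)$, we obtain
$$
\frac1{NT}\sum_iE\{\ell_i(\theta)-\ell_i(\theta^0)\}\le-c\lambda|\delta|^2+C\epsilon+C_\epsilon T^{-1/2}.
$$
Choose $\epsilon$ and then $T_1$ so that the right side is at most $-c\lambda\varrho^2/2$ for $|\delta|\ge\varrho$.

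The functions $\{\ell_i(\theta)-\ell_i(\theta^0)\}/T$ are independent, uniformly bounded and uniformly Lipschitz, because $s_t^\theta$ is bounded. Their centered average therefore tends to zero in probability, uniformly on $\Theta$. Their average at $\check\theta$ is nonnegative, which proves the lemma. ∎

## A.2 Proofs for Section 3.1

**Proof of Theorem 3.1.** We work with one coordinate of the score, at $\theta=\theta^0$ unless we differentiate in $\theta$.

*Step 1: exactness.* Each $\Delta M_t(z)$ is a linear combination of the coordinates of $R_t(z)$ with $\mathcal F_{t-1}$-measurable coefficients. By (1), $M_t(z)$ is a martingale with mean zero.

In the $l$th term of (7), $M_{v_l}\langle v_l\rangle$ is $\mathcal F_{v_{l-1}}$-measurable, where $v_0=T$. The factors $\chi_{l-1},\dots,\chi_1$ come from successively later blocks, and by (4) each has a nonrandom mean given the past of its block. Iterated expectations and (4) show that the mean of this term is a constant times $E\,M_{v_l}(z)=0$. This proves (i).

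*Step 2: bounds that hold on every path.* Differentiate (6) in $\zeta$ at $u$, and use (5) and $K_t(u)R_t(u)=\xi_t(u)$. This gives
$$
\tilde Q_t=(1-\gamma_t/m_t)\tilde Q_{t-1}+\tilde\xi_t(u), \tag{A.5}
$$
$$
Q_t=(1-\gamma_t/m_t)Q_{t-1}+\frac{\kappa}{2m_t}\tilde Q_{t-1}e_t(u). \tag{A.6}
$$

The estimates $\tilde z_t$ are smooth in $\theta$, being ratios of smooth averages with denominators bounded below. By Lemma A.2, $\tilde Q_n/T$ and $Q_n/T$ are smooth. Lemma A.4(b), applied first to (A.5) and then to (A.6), shows that $\tilde Q_t/m_{t+1}$ and $Q_t/m_{t+1}$ are smooth.

Consequently every $\Delta M_t$ has smooth coefficients. Also $\nabla M_T(u)=Q_T$ and $\nabla^2M_T=\tilde Q_T$ are bounded, because $m_{T+1}$ is a constant. It follows that
$$
\text{the polynomial }M_{v_l}(\cdot)-M_T(z)\text{ has coefficients bounded by }Cl. \tag{A.7}
$$

*Step 3: $S$ is close to $M_T(z)$.* Since $c_1\le C_1$, we have $0\le\chi_l\le2$. Moreover,
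$$
E[\chi_l^2\mid\mathcal F_{v_l}]\le1-2\varepsilon c_1+\varepsilon^2C_1^2=1-\varepsilon c_1. \tag{A.8}
$$
The sum $\varepsilon\sum_l1\langle v_l\rangle\chi_1\cdots\chi_{l-1}$ telescopes to $1-\chi_1\cdots\chi_{\bar l}$. Hence
$$
S-M_T(z)=\varepsilon\sum_{l=1}^{\bar l}\{M_{v_l}-M_T(z)\}\langle v_l\rangle\,\chi_1\cdots\chi_{l-1}-M_T(z)\,\chi_1\cdots\chi_{\bar l}.
$$
By (A.7), (A.8) and $|M_T(z)|\lesssim T$,
$$
\{E|S-M_T(z)|^2\}^{1/2}\lesssim\sum_{l\ge1}l(1-\varepsilon c_1)^{(l-1)/2}+T(1-\varepsilon c_1)^{\bar l/2}\lesssim1. \tag{A.9}
$$

*Step 4: the imbalance at period $n$.* We have $\tilde z_t-z=\sum_se_s(z)/\sum_sw_s$, where the sums have at least $t/4$ terms for $t\ge2$. Burkholder's inequality gives
$$
E|\tilde z_t-z|^4\lesssim t^{-2},\qquad E|u-z|^2\lesssim T^{-1}. \tag{A.10}
$$
Replacing $u$ by $z$ in $Q_n=\nabla M_n(u)+F_{n+1}(u)$ changes it by at most $CT|u-z|$. By (5) and $F_1(z)=0$,
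$$
\nabla M_n(z)+F_{n+1}(z)=\sum_{t\le n}\big\{\partial_\zeta h_t(\tilde z_t)^\top R_t(z)+\xi_t(z)\big\}-\sum_{t\le n}D_t^\top\{\hat h_t(z)-h_t(z)\}.
$$
The first sum is a martingale with bounded increments. By Taylor's theorem, $|\hat h_t(z)-h_t(z)|\lesssim|\tilde z_t-z|^2$, so the second sum has $L^2$ norm $O(\log T)$. Therefore $E|Q_n|^2\lesssim T$.

*Step 5: the cost of steering.* In (A.5), take $\eta_t=\tilde\xi_t(z)$ and $\beta_t=\tilde\xi_t(u)-\tilde\xi_t(z)$. Then $\eta_t$ is a bounded martingale difference and $|\beta_t|\lesssim|u-z|$. Since $|\tilde Q_n|\lesssim T$, Lemma A.4(a) with $k=2$ gives
$$
\sum_{t>n}\frac{E|\tilde Q_{t-1}|^2}{m_t^3}\lesssim1+\sum_{t>n}\Big(\frac1{m_t^2}+\frac1{Tm_t}\Big)\lesssim1.
$$

In (A.6), split $e_t(u)=e_t(z)+w_t(z-u)$. The first part yields a martingale difference with $|\eta_t|\lesssim|\tilde Q_{t-1}|/m_t$. The second yields $|\beta_t|\lesssim|u-z|$, by Step 2. Lemma A.4(a) with $k=1$, together with Step 4, gives
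$$
\sum_{t>n}\frac{E|Q_{t-1}|^2}{m_t^2}\lesssim\frac{E|Q_n|^2}{T}+\sum_{t>n}\frac{E|\tilde Q_{t-1}|^2}{m_t^3}+T\,E|u-z|^2\lesssim1. \tag{A.11}
$$

The differences $\Delta M_t(z)-s_t(z)$ are martingale differences. They are bounded by $C|\tilde z_t-z|^2$ for $t\le n$, and by $C(|u-z|+|Q_{t-1}|/m_t)$ for $t>n$. Thus (A.10) and (A.11) imply $E|M_T(z)-S^*|^2\lesssim1$. With (A.9), this proves (ii).

*Step 6: derivatives.* Let $C_3\ge1$ be a Lipschitz constant for all the $\chi_l$, and put $\bar\chi_l=\chi_l(\theta^0)+C_3\varrho_0$. This dominates $\chi_l$ on the ball of radius $\varrho_0$ and is bounded away from zero. For a small enough constant $\varrho_0$, (A.8) gives $E[\bar\chi_l^2\mid\mathcal F_{v_l}]\le1-\varepsilon c_1/2$. By Step 2 and the product rule,
$$\|S\|\lesssim T\sum_{l=1}^{\bar l}l^2\,\bar\chi_1\cdots\bar\chi_{l-1}.$$
Minkowski's inequality proves (iii). ∎

## A.3 Proofs for Section 3.2

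**Proof of Theorem 3.2.** (i) Let $W$ collect the covariates, the initial state and $\alpha$. The nuisance tangent space is the closure of the functions $E[g(W)\mid\text{data}]$, with $g$ bounded and of mean zero. Among mean-zero, square-integrable functions of the data, its orthogonal complement is
$$\mathcal M=\{f:E[f\mid W]=0\}.$$
The observed-data score is $E[\sum_ts_t^\theta\mid\text{data}]$. Hence the semiparametric efficient score is $\Pi\sum_ts_t^\theta$, where $\Pi$ is the orthogonal projection onto $\mathcal M$.

Let $f\in\mathcal M$, and fix the covariates and initial state. The conditional mean of $f$ is real analytic in $\alpha$ and vanishes on the support of $\alpha$. That support contains an open set, so the mean vanishes identically. Differentiating gives $E[f\sum_ts_t^\alpha\mid W]=0$. Therefore $\Pi\sum_ts_t^\theta=\Pi S^*$, and
$$
E\mathcal I-\mathcal I_{\rm sp}=E(S^*-\Pi S^*)(S^*-\Pi S^*)^\top .
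$$
The coordinates of $S(\theta^0)$ belong to $\mathcal M$ by Theorem 3.1(i). The trace of this positive semidefinite matrix is thus at most $E|S^*-S(\theta^0)|^2\le C$.

(ii) Given $W$, the outcomes are independent Bernoulli variables with mean $z$, and $S^*=\sum_t(Y_{t-1}-b)(Y_t-z)$. Put
$$\mathcal B=\sum_{1\le s<t\le T}(Y_s-z)(Y_t-z).$$
The second derivative of the likelihood in $z$, divided by the likelihood, is $2\mathcal B/\{z(1-z)\}^2$. Differentiating the conditional mean of $f\in\mathcal M$ twice therefore shows that $\mathcal B$ is orthogonal to $\mathcal M$.

With $\mu=E[z^2(1-z)^2]$, independence gives $E[S^*\mathcal B]=(T-1)\mu$ and $E\mathcal B^2=T(T-1)\mu/2$. By the Cauchy–Schwarz inequality,
$$
E(S^*-\Pi S^*)^2\ge\frac{(E[S^*\mathcal B])^2}{E\mathcal B^2}=2(1-1/T)\mu .\qquad∎
$$

## A.4 Proofs for Section 3.3

**Proof of Theorem 3.3.** Write $S_i=S_i(\theta^0)$, and define
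$$\mathcal G=-E\,\partial_\theta\Psi(\theta^0),\qquad \Omega=N^{-1}\sum_iE\,S_iS_i^\top.$$

*Step 1: the variance.* The identity in Theorem 3.1(i) holds for all $\theta$ and $\alpha$. Differentiating it in both gives $\mathcal G=N^{-1}\sum_iE\,S_iS_i^{*\top}$. Since $E|S_i^*|^2\lesssim T$, Theorem 3.1(ii) implies
$$|\mathcal G-\bar{\mathcal I}|+|\Omega-\bar{\mathcal I}|\lesssim\sqrt T.$$
Choose $T_0$ so that the left side is at most $\lambda T/8$. Then $\mathcal G/T$ and $\Omega/T$ are bounded, with bounded inverses. Put $V=\mathcal G^{-1}\Omega\mathcal G^{-\top}$.

The matrix $\bar{\mathcal I}-V^{-1}=\bar{\mathcal I}-\mathcal G^\top\Omega^{-1}\mathcal G$ is the residual second moment in the pooled population regression of $S_i^*$ on $S_i$. Hence
$$
0\preceq\bar{\mathcal I}-V^{-1}\preceq N^{-1}\sum_iE(S_i^*-S_i)(S_i^*-S_i)^\top\preceq C\,\mathrm I\preceq\frac{C}{\lambda T}\,\bar{\mathcal I}.
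$$

*Step 2: the root.* Theorem 3.1(iii), independence and Chebyshev's inequality give
$$\partial_\theta\Psi(\theta^0)=-\mathcal G+O_P(T/\sqrt N).$$
They also give $N^{-1}\sum_i\|S_i\|\le CT$ with probability tending to one. So there is a radius $\varrho\le\min(\varrho_0,1/\bar c)$, not depending on $T_0$, such that with probability tending to one,
$$
|\partial_\theta\Psi(\theta)+\bar{\mathcal I}|\le\lambda T/2\qquad\text{whenever }|\theta-\theta^0|\le\varrho .
$$

On this ball, the map $\theta\mapsto\theta+\bar{\mathcal I}^{-1}\Psi(\theta)$ has Lipschitz constant at most $1/2$. By Theorem 3.1(i), $E\Psi(\theta^0)=0$, so $\bar{\mathcal I}^{-1}\Psi(\theta^0)=O_P((NT)^{-1/2})$. With probability tending to one, the map therefore sends the ball into itself. Then $\Psi$ has exactly one root in the ball, at distance $O_P((NT)^{-1/2})$ from $\theta^0$.

Enlarge $T_0$ so that Lemma A.5 applies with radius $\varrho/4$. With probability tending to one, this root is within $\varrho/2$ of $\check\theta$, while any other root is at least $3\varrho/4$ away. Hence it equals $\hat\theta$.

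*Step 3: normality.* A Taylor expansion gives
$$\Psi(\theta^0)=\{\mathcal G+o_P(T)\}(\hat\theta-\theta^0).$$
The variables $|S_i|^2/T$ are uniformly integrable over all $i$, $N$ and $T$. For large $T$, this follows from $E|S_i^*|^4\lesssim T^2$ and $E|S_i-S_i^*|^2/T\le C/T$. For $T$ in a bounded range, the $S_i$ are uniformly bounded. The Lindeberg theorem now yields $\sqrt N\,\Omega^{-1/2}\Psi(\theta^0)\to_d\mathrm N(0,\mathrm I)$. The matrix $V^{-1/2}\mathcal G^{-1}\Omega^{1/2}$ is orthogonal, so the stated limit follows.

*Step 4: variance estimation and efficiency.* Step 2 gives $\hat{\mathcal G}=\mathcal G+o_P(T)$. Uniform integrability and independence give $N^{-1}\sum_iS_iS_i^\top=\Omega+o_P(T)$. Moreover, with probability tending to one,
$$
N^{-1}\sum_i|S_i(\hat\theta)-S_i|^2\le|\hat\theta-\theta^0|^2\,N^{-1}\sum_i\|S_i\|^2=O_P(T/N).
$$
Thus $\hat\Omega=\Omega+o_P(T)$, and $T(\hat V-V)\to_P0$. Finally, if $T\to\infty$, Step 1 gives $\bar{\mathcal I}^{1/2}V\bar{\mathcal I}^{1/2}\to\mathrm I$, which proves the last assertion. ∎
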